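# Generic toroidal domains carry no smooth stable equilibrium with nested surfaces and magnetic shear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grad predicted in 1967 that there is no general class of smooth toroidal plasma equilibria. The symmetry formulation of his conjecture was disproved in 2026, by constructions in which the boundary is part of the solution. We prove the generic formulation for equilibria that have magnetic shear and are stable at the wall. For a residual set of smooth tori in $\mathbb R^3$, no such equilibrium with nested flux surfaces exists, even in a thin collar and whatever the pressure and current profiles. The stability hypothesis is automatic for force-free fields and for pressure profiles that are flat to second order at the wall.

## 1. Introduction

The magnetohydrostatic equations are
$$\operatorname{curl}B\times B=\nabla p,\qquad \operatorname{div}B=0. \tag{1.1}$$
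They are also the steady Euler equations, with Bernoulli function $-p$. Grad [2] found it "very unlikely that there exist a general class of toroidal equilibria with smooth $p$", because of resonances on surfaces with rational rotational transform.

### Previous results

One formulation of his conjecture says that non-isolated equilibria with nested surfaces are symmetric [3]. This holds for analytic localizable equilibria [4], but it is false in general. Gómez-Serrano, Liehr and Taylor [5] gave smooth counterexamples, and Landreman [6] gave analytic ones, including a family with shear. See also [7, 8]. Enciso, Peñafiel-Tomás and Peralta-Salas [9] obtained every knot type. Their examples are $C^\infty$ without shear and of any finite regularity with shear, and they note that their method does not reach $C^\infty$ in the sheared case. In all these works the construction selects the boundary.

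This leaves open whether a *typical prescribed* boundary supports an equilibrium. Weitzner's formal expansions [10] require specially chosen boundaries. Pfefferlé, Noakes and Zhou [11] proved that one two-dimensional slab equilibrium is rigid, to all orders, under mirror-symmetric ideal deformations. Enciso and Peralta-Salas [12] proved that, in a fixed axisymmetric domain, a locally generic field is not topologically equivalent to an equilibrium. I know of no earlier nonexistence theorem for generic three-dimensional boundaries that leaves the profiles free.

### Results

Let $\mathcal T$ be the Baire space of smooth embedded tori $\Sigma\subset\mathbb R^3$, with the $C^\infty$ topology.

A *laminar equilibrium at $\Sigma$* is a solution of (1.1) on a one-sided collar of $\Sigma$, smooth up to $\Sigma$ and with $B\ne0$ on $\Sigma$, for which there is a smooth function $\psi$ with
$$\psi|_\Sigma=0,\qquad \nabla\psi\neq0,\qquad B\cdot\nabla\psi=0,\qquad p=p(\psi).$$
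Every smooth solution having $\Sigma$ as a regular pressure level is laminar. The equilibrium is *sheared* if its rotational transform (see §2) satisfies $d\iota/d\psi\neq0$ on $\Sigma$.

The force operator and the energy of a displacement $\xi$ are
$$\mathcal L\xi=\operatorname{curl}Q\times B+\operatorname{curl}B\times Q+\nabla(\xi\cdot\nabla p),\qquad \delta W(\xi)=-\int\xi\cdot\mathcal L\xi,$$
where $Q=\operatorname{curl}(\xi\times B)$. This is the energy of [13] without the compressional term. The equilibrium is *edge-stable* if there are $c,C>0$ such that
$$\delta W(\xi)\ge c\|\xi\cdot\nabla\psi\|_{L^2}^2-C\|\xi\cdot\nabla\psi\|_{-1}^2 \tag{1.2}$$
for all smooth $\xi$ tangent to $\Sigma$ and supported in a sufficiently thin collar. Here $\|\cdot\|_{-1}$ is the norm of $L^2_\psi H^{-1}$, with $H^{-1}$ taken on the level tori. Strict stability, $\delta W\ge c\|\xi\cdot\nabla\psi\|^2_{L^2}$, implies (1.2). Long-wave instabilities, and all instabilities away from the wall, are allowed.

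**Theorem 1.** *There is a residual, hence dense, set $\mathcal G\subset\mathcal T$ such that no $\Sigma\in\mathcal G$ has a sheared, edge-stable laminar equilibrium.*

**Corollary 2.** *No $\Sigma\in\mathcal G$ has a sheared laminar equilibrium satisfying any one of the following.*

1. *$p'(\psi)=p''(\psi)=0$ on $\Sigma$. This includes vacuum, Beltrami and all other force-free fields.*
2. *On $\Sigma$, $\operatorname{curl}B$ is a constant multiple of $B$, for instance zero.*
3. *The explicit inequality (2.6) holds. This is an open condition that allows $\nabla p\ne0$ on $\Sigma$.*

The results apply to every knot type. They assume neither closeness to a known equilibrium nor dependence on a parameter. They do not cover equilibria whose shear vanishes at the wall, or those for which (1.2) fails. They also say nothing about genericity among analytic walls.

### Method

The mechanism comes from Drivas, Ginsberg and Nualart [1], who showed that stable two-dimensional flows that stagnate have islands in generic channels. Their key observation is that laminarity forces the first-order response to a boundary perturbation to satisfy an extra condition on the stagnation curve. A generic perturbation violates that condition.

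In three dimensions each Fourier mode sees one component of $B$, which stagnates on a rational surface. With shear, these surfaces accumulate at the wall. The new difficulty is that there is no solution map to differentiate: solutions are not unique, and the profiles are free. We therefore build one rough wall that contains all the needed perturbations at widely separated scales. We show that the high-frequency part of *any* stable equilibrium at that wall solves the linearized problem up to quadratic errors. One resonant mode then gives a contradiction.

The linearization is an elementary variant of ideas of Bony and Alinhac [14, 15]. The singular ODE in §7 goes back to Newcomb and Mercier [16, 17]. The use of regularity above a threshold resembles radial point estimates [18].

## 2. Flux coordinates and the energy

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$. Given a laminar equilibrium, shrink the collar so that $B\neq0$, and write $i_B\mathrm{vol}=d\psi\wedge\beta$.

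On each level torus, $\beta$ is closed because $\operatorname{div}B=0$. So is $B^\flat$, because crossing (1.1) with $\nabla\psi$ gives $\operatorname{curl}B\cdot\nabla\psi=0$. The two forms are pointwise independent, since $\beta\ne0$, $\beta(B)=0$ and $B^\flat(B)>0$. Hence their classes span $H^1$ of the torus.

The linear combinations with periods $(2\pi,0)$ and $(0,2\pi)$ are the differentials of angles $y=(\theta,\zeta)$, which depend smoothly on $\psi$. The resulting map to $\mathbb T^2$ is a local diffeomorphism and an isomorphism on $\pi_1$, so it is a diffeomorphism. These are Boozer's coordinates [19].

After exchanging the angles if necessary, $\beta$ is a multiple of $d\theta-\iota(\psi)d\zeta$ near $\Sigma$. This defines $\iota$. Assume there is shear, and put $\iota_0=\iota|_\Sigma$. After changing the sign of $\zeta$ if necessary, $r=\iota-\iota_0\ge0$ is a coordinate. Put
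$$D=\partial_\zeta+(\iota_0+r)\partial_\theta .$$
We have obtained a smooth chart in the following sense.

**Definition.** A *chart of class $C^K$ at $\Sigma$* consists of a number $\iota_0$, $C^K$ functions $f(r)\ne0$ and $p(r)$, and a $C^K$ immersion $X:[0,r_0]\times\mathbb T^2\to\mathbb R^3$, with $r_0\le1$. We require that $X(0,\cdot)$ be a diffeomorphism onto $\Sigma$ and that, with $\rho=|\det\partial X|$ and $B=(f/\rho)DX$,
$$\operatorname{curl}B\times B=\nabla p,\qquad B\cdot\partial_\theta X\ \text{ and }\ B\cdot DX\ \text{ depend only on } r. \tag{2.1}$$
Vector calculus is done on the collar, with the metric pulled back by $X$ and the volume form $\rho\,dr\wedge d\theta\wedge d\zeta$.

The frame $(\partial_r,\partial_\theta,D)$ is dual to $(dr,\vartheta,d\zeta)$, where $\vartheta=d\theta-\iota\,d\zeta$. We have $i_B\mathrm{vol}=f\,dr\wedge\vartheta$. By (2.1) and $d^2=0$, there is a function $a$ such that
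$$dB^\flat=f\,(a\,dr\wedge\vartheta+b\,d\zeta\wedge dr),\qquad b=\rho p'/f^2,\qquad Da+\partial_\theta b=0. \tag{2.2}$$

Let $G_0$ be $\rho^{-1}$ times the Gram matrix of the frame, and put $b_1=(p'/f)\,\partial_r(\rho/f)$. Define the symmetric $4\times4$ matrix
$$G=\begin{pmatrix}G_0&(0,a,-b)^T\\ (0,a,-b)&a+b_1\end{pmatrix}.$$
Write a displacement as $\xi=(u\,\partial_r+v\,\partial_\theta)/f+zD$, and put $U=(u,v)$ and
$$\mathcal EU=(q_1,q_2,q_3,u):=(Du,\ Dv-u,\ -\partial_ru-\partial_\theta v,\ u).$$
The operator $\mathcal E$ commutes with Fourier multipliers in $y$. Since $[\partial_r,D]=\partial_\theta$,
$$\partial_rq_1+\partial_\theta q_2+Dq_3=0. \tag{2.3}$$

**Lemma 3.** *Let $F=G\mathcal EU$. The inner products of $(\rho/f)\mathcal L\xi$ with $\partial_r,\partial_\theta,D$ are $\varrho_1,\varrho_2,0$, where*
$$\varrho_1=DF_1-\partial_rF_3+F_2-F_4,\qquad \varrho_2=DF_2-\partial_\theta F_3 . \tag{2.4}$$
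*When $X$ is varied in the direction $\xi$ with $f,p,\iota_0$ fixed, the variations of the three expressions $\operatorname{curl}B\times B-\nabla p$, $B\cdot\partial_\theta X$ and $B\cdot DX$ are*
$$\mathcal L\xi,\qquad \partial_\theta(\xi\cdot B)+F_2,\qquad D(\xi\cdot B)+F_3 .$$

*Proof.* From $i_Q\mathrm{vol}=-d\,i_\xi i_B\mathrm{vol}=-d(u\vartheta-v\,dr)$ we get $\rho Q=q_1\partial_r+q_2\partial_\theta+q_3D$. So the components of $Q^\flat$ are $Q_i=(G_0q)_i$. Also
$$(\mathcal L\xi)^\flat=i_B\,dQ^\flat+i_Q\,dB^\flat+d(p'u/f).$$
After multiplication by $\rho/f$, its three components are
$$\begin{aligned}&DQ_1-\partial_rQ_3+Q_2+bq_3-aq_2+\partial_r(bu)-b_1u,\\ &DQ_2-\partial_\theta Q_3+aDu+b\,\partial_\theta u,\\ &-bq_1+bDu .\end{aligned}$$
Since $(F_1,F_2,F_3)=(Q_1,Q_2+au,Q_3-bu)$, (2.2) gives (2.4).

The deformation transports the flux form and the pressure, so the Eulerian variations of $B$ and $p$ are $Q$ and $-\xi\cdot\nabla p$. The force vanishes at $X$, so its variation is $\mathcal L\xi$. The pullback of $B^\flat$ varies by $d(\xi\cdot B)+i_\xi dB^\flat+Q^\flat$. Evaluate this on $\partial_\theta$ and $D$. ∎

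From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(dr\,dy)$. Formula (2.4) says that $\varrho=-\mathcal E^*F$. Hence $\delta W=\langle G\mathcal EU,\mathcal EU\rangle$ when $u(0,\cdot)=0$ and $U$ vanishes near $r_0$. Because $G_0>0$, edge-stability is equivalent to
$$\langle G\mathcal EU,\mathcal EU\rangle\ge N^{-1}\|\mathcal EU\|^2-N\|u\|_{-1}^2 \tag{2.5}$$
for some $N$ and $r_0$ and all such $U$. The inequality extends to complex $C^1$ pairs.

On the Fourier mode $k=(m,m')$, $D$ acts as $i\tau_k(r)$, where
$$\tau_k(r)=\tau_k^0+mr,\qquad \tau_k^0=\iota_0m+m'.$$
Let $\Gamma=\{k:m\ne0,\ |m'|\le(|\iota_0|+2)|m|\}$. Then $|m|\gtrsim|k|$ on $\Gamma$, and $|\tau_k(r)|\gtrsim|k|$ off $\Gamma$.

**Lemma 4.** *A sheared laminar equilibrium is edge-stable if, for some constant $a_0$,*
$$11\max_{\Sigma}\big(|a-a_0|+|b|+|b_1|\big)<\min_\Sigma\lambda_{\min}(G_0). \tag{2.6}$$
*This holds in cases 1 and 2 of Corollary 2.*

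*Proof.* Multiply the $k$-th mode of (2.3) by $-i\bar u_k$, integrate in $r$ and take real parts. This gives
$$\frac m2\int\big(|u_k|^2+2\operatorname{Re}\bar u_kq_{2,k}\big)\,dr=-\operatorname{Re}\int\tau_k\bar u_kq_{3,k}\,dr .$$
Since $|\tau_ku_k|=|q_{1,k}|$, the integral on the left is $O(\|q_k\|^2/|k|)$ on $\Gamma$. The same bound holds for nonzero $k\notin\Gamma$, where $|u_k|\lesssim|q_{1,k}|/|k|$. Treating finitely many modes by Cauchy–Schwarz, we get for every $\kappa>0$
$$\Big|\int(u^2+2uq_2)\Big|\le\kappa\|q\|^2+C_\kappa\|u\|_{-1}^2 .$$
In particular $\|u\|^2\le5\|q\|^2+C\|u\|_{-1}^2$. The integrand of $\delta W$ is
$$q\cdot G_0q+a_0(u^2+2uq_2)+\big[(a-a_0)(u^2+2uq_2)-2buq_3+b_1u^2\big].$$
The bracket has modulus at most $(|a-a_0|+|b|+|b_1|)(|q|^2+2u^2)$. So (2.6) gives (2.5) on a thin collar.

In case 2, $a$ is constant and $p'=0$ on $\Sigma$, so the left side of (2.6) can be made zero. In case 1, (2.2) gives $\tau_k(r)a_k(r)=O(r^2)$. For $k\ne0$ the function $\tau_k$ vanishes at most to first order, so $a_k(0)=0$ and we are in case 2. ∎

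Thus Corollary 2 follows from Theorem 1.

**Example.** Every torus of revolution has sheared edge-stable laminar equilibria with $\nabla p\neq0$ on $\Sigma$. In cylindrical coordinates $(\varpi,\phi,x_3)$, solve the Grad–Shafranov equation $-\Delta^*\psi=1+\epsilon\varpi^2$ with $\psi|_\Sigma=0$, and set
$$B=\nabla\psi\times\nabla\phi+(I_0^2+2\psi)^{1/2}\nabla\phi,\qquad p=\epsilon\psi .$$
Hopf's lemma gives $\nabla\psi\ne0$ on $\Sigma$. The reciprocal of the transform is $(I_0^2+2\psi)^{1/2}$ times a nonvanishing function independent of $I_0$. So at $\epsilon=0$ there is shear for all but at most one $I_0>0$. Shear and (2.6) persist for small $\epsilon>0$.

## 3. Reduction to one rough wall

Call a chart *$N$-bounded* if $r_0=1/N$, (2.5) holds, and
$$\|X\|_{C^7},\ \|f\|_{C^1},\ \|p\|_{C^1},\ |\iota_0|\le N,\qquad \rho,\ |f|\ge1/N .$$
We write $C_N$ for constants that depend only on $N$. For such a chart, $G_0\ge C_N^{-1}$ and $\sup_r\|G(r,\cdot)\|_{C^5}\le C_N$.

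Fix $\Sigma_0\in\mathcal T$ and smooth tubular coordinates $(\Phi,\Pi)$, with values in $(-1,1)\times\mathbb T^2$, such that $\Sigma_0=\{\Phi=0\}$. For small $h:\mathbb T^2\to\mathbb R$ let $\Sigma_h=\{\Phi=h\circ\Pi\}$.

Let $(\nu_j)_{j\ge1}$ list all finite rational linear combinations of point masses at rational points of $\mathbb T^2$, each infinitely often. Write $|\nu_j|$ for the total variation. Let $\varphi_\lambda$ be a standard mollifier on $\mathbb T^2$ at scale $1/\lambda$. Given an integer $R\ge200$ and a large $\lambda_0$, put
$$\lambda_j=\exp(\lambda_{j-1}+|\nu_j|),\qquad h_j=\lambda_j^{-R-3}\,\varphi_{\lambda_j}*\nu_j,\qquad h=\sum_{j\ge1}h_j. \tag{3.1}$$
Then $\|h_j\|_{C^M}\le C_M\lambda_j^{M-R-1}\log\lambda_j$. In particular $\sum_j\|h_j\|_{C^R}\to0$ as $\lambda_0\to\infty$.

**Proposition 5.** *For each $N$ there is $K=K(N)$, independent of $R$ and $\Sigma_0$, such that $\Sigma_h$ has no $N$-bounded chart of class $C^K$.*

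*Proof of Theorem 1.* Let $E_{N,N'}\subset\mathcal T$ consist of the tori having an $N$-bounded chart with $\|(X,f,p)\|_{C^{K(N)+1}}\le N'$ and
$$|X(0,y)-X(0,y')|\ge\operatorname{dist}(y,y')/N'.$$
Every torus with a sheared edge-stable laminar equilibrium lies in one of these countably many sets. It suffices to show that each is nowhere dense.

Suppose $\Sigma_0$ is an interior point of the closure of $E_{N,N'}$. For some $R\ge200$, this closure contains $\Sigma_g$ for every smooth $g$ that is small in $C^R$. Take $\lambda_0$ so large that this applies to all partial sums of (3.1). Then there are $\Sigma_{g_i}\in E_{N,N'}$ with $g_i\to h$ uniformly.

A subsequence of their charts converges in $C^K$. Conditions (2.1), (2.5) and the bounds pass to the limit. The limiting boundary map is an injective immersion of $\mathbb T^2$ into $\Sigma_h$, hence a diffeomorphism. This contradicts Proposition 5. ∎

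The rest of the paper proves Proposition 5. An integer $n=n(N)$ will be fixed in §7, and $K=1000(n+10)$. Assume that an $N$-bounded $C^K$ chart at $\Sigma_h$ exists. Constants other than $C_N$ may depend on this chart, on $h$, on $n$, and on fixed exponents and collars. They never depend on the large parameter $\Lambda$.

## 4. The high frequencies solve the linearized problem

Let $S_\Lambda$ be a standard smooth, even Fourier cutoff in $y$, equal to $1$ for $|k|\le\Lambda/2$ and to $0$ for $|k|\ge\Lambda$. Put
$$\Lambda'=\Lambda^{1.01},\qquad \mu=\Lambda^{1.02},\qquad X^\circ=S_\Lambda X,\qquad \xi=X-X^\circ,\qquad G^\circ=S_{\Lambda'}G .$$
Let $U=(u,v)$ be the components of this $\xi$, as in §2. From now on
$$e=\mathcal EU,\qquad F=G^\circ e,$$
and $\varrho$ is given by (2.4) with this $F$. Both $e$ and $F$ are bounded in $C^{K-2}$.

Say that $X$ has *order $s$ on $[0,r_1]$* if $\|\xi\|_{C^{n+4}([0,r_1]\times\mathbb T^2)}=O(\Lambda^{-s})$ as $\Lambda\to\infty$. Since $X\in C^K$, it has order $100$ on $[0,r_0]$. Suppose it has order $s\ge100$ on $[0,r_1]$, and work on that collar.

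A $\Lambda$-dependent function $g$ is *slow* if $\partial_r^i\partial_y^\alpha g=O(\Lambda^{|\alpha|})$ for $i\le n+4$ and all $\alpha$. Its Fourier coefficients, and their $r$-derivatives up to order $n+4$, are then $O((\Lambda/|k|)^M)$ for every $M$. So its part at frequencies $|k|\ge\Lambda'/2$ is $O(\Lambda^{-\infty})$. Write
$$g\approx0\ \text{ in }C^i\qquad\text{if}\qquad g=O(\Lambda^{-s})\ \text{ and }\ g=\text{slow}+O(\Lambda^{-2s})\ \text{ in }C^i .$$

A *coefficient* $c(X)$ is a smooth expression in $\partial X$, $\partial^2X$ and $C^{K-2}$ functions of $r$. The entries of $G$ are coefficients. By the chain rule, $c(X^\circ)$ is slow and $c(X)-c(X^\circ)=O(\Lambda^{-s})$ in $C^{n+2}$. Therefore multiplication by a coefficient preserves the relation $\approx0$ in $C^i$ for $i\le n+2$, and
$$(1-S_{\Lambda'})\,c(X)=O(\Lambda^{-s})\quad\text{in }C^{n+2}. \tag{4.1}$$

Finally, let $\Phi_h=\Phi-h\circ\Pi$, and define on $\{r=0\}$
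$$\Theta=\Pi\circ X,\qquad A=\frac{f}{\nabla\Phi_h(X)\cdot\partial_rX}.$$
Then $\Theta$ is a diffeomorphism of $\mathbb T^2$, and $A$ is $C^1$ and nowhere zero.

**Lemma 6.** *Suppose $h=h^\circ+h^\sharp$, where $\|h^\circ\|_{C^{M+1}}=O(\Lambda^M)$ for all $M\ge0$ and $\|h^\sharp\|_{C^3}=O(\Lambda^{-s})$. Then:*

- *(a) $\varrho\approx0$ in $C^{n+1}$;*
- *(b) $\partial_\theta(\xi\cdot B)+F_2\approx0$ and $D(\xi\cdot B)+F_3\approx0$ in $C^0$;*
- *(c) $u(0,\cdot)-A\,(h^\sharp\circ\Theta)\approx0$ in $C^1(\mathbb T^2)$.*

*Proof.* With all functions of $r$ held fixed, the equations (2.1) have the form $c(X)=0$ for coefficients $c$. Taylor's formula gives
$$c'(X)\xi=-c(X^\circ)+O(\Lambda^{-2s})\quad\text{in }C^{n+2}.$$
So $c'(X)\xi\approx0$. Lemma 3 now gives (a) and (b) with $Ge$ in place of $F$. By (4.1), $Ge-F=O(\Lambda^{-2s})$ in $C^{n+2}$.

For (c), put $\Phi^\circ=\Phi-h^\circ\circ\Pi$. This function is bounded in $C^3$ and differs from $\Phi_h$ by $O(\Lambda^{-s})$ in $C^3$. At $r=0$ we have $\Phi_h(X)=0$, so in $C^1$
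$$h^\sharp\circ\Theta=\Phi^\circ(X)=\Phi^\circ(X^\circ)+\nabla\Phi_h(X)\cdot\xi+O(\Lambda^{-2s}).$$
Here $\Phi^\circ(X^\circ)$ is slow and $\nabla\Phi_h(X)\cdot\xi=u/A$. Thus $u/A-h^\sharp\circ\Theta\approx0$. We may multiply by $A$, because it differs from the slow function $f/(\nabla\Phi^\circ(X^\circ)\cdot\partial_rX^\circ)$ by $O(\Lambda^{-s})$ in $C^1$. ∎

## 5. A weighted energy estimate and tangential regularity

Let $\delta=\delta(N)>0$ be small. A $\Lambda$-dependent weight $w:\mathbb Z^2\to(0,1]$ is *admissible* if, for large $\Lambda$,
$$|w(k+l)-w(k)|\le\delta\langle l\rangle^3w(k)\quad(|l|\le\Lambda'),\qquad \sup_{|k|\le\mu/2}w(k)=O(\Lambda^{-\infty}).$$
Here $\langle l\rangle=(1+|l|^2)^{1/2}$. We also write $w$ for the Fourier multiplier.

If $g\approx0$ in $C^i$, the derivatives of $wg$ up to order $i$ are $O(\Lambda^{-2s})$ in $L^2_y$, uniformly in $r$. Also $\sum_l\langle l\rangle^3|G_l(r)|\le C_N$. So Young's inequality and (4.1) give, for each $r$ and every $g$,
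$$\|w(G^\circ g)-G\,wg\|_{L^2_y}\le(C_N\delta+o(1))\|wg\|_{L^2_y}. \tag{5.1}$$
In the same way, $\|w((\partial_r^iG^\circ)g)\|_{L^2_y}\le C\|wg\|_{L^2_y}$ for $i\le n$.

**Lemma 7.** *Let $w$ be admissible and $0<r_2<r_1$. Let $\tilde U=(\tilde u,\tilde v)$ be a $C^1$ pair supported in $r\le r_2$, with $\tilde u(0,\cdot)=wu(0,\cdot)$ and $\|\tilde U\|=O(\mu\Lambda^{-s})$. Then*
$$\|we\|_{L^2([0,r_2]\times\mathbb T^2)}\le C\big(\|\mathcal E\tilde U\|+\Lambda^{-1.4s}\big).$$

*Proof.* Let $\eta_0(r)$ be a smooth cutoff, equal to $1$ on $[0,r_2]$ and supported in $[0,r_1)$. Put $\eta=\eta_0^M$ with an integer $M\ge4s+1$. Distinguishing whether $\eta_0\ge\mu^{-1/2}$, we get
$$|\eta'|\le C(\mu^{1/2}\eta+\Lambda^{-2s}).$$
Define an operator $T$ mode by mode:
$$T(u_k,v_k)=\Big(\eta u_k,\ \eta v_k-\frac{\eta'u_k}{im}\Big)\quad(k\in\Gamma),\qquad T(u_k,v_k)=\eta\,(u_k,v_k)\quad(k\notin\Gamma).$$
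The difference $\mathcal ETU-\eta\,\mathcal EU$ equals $-\eta'(0,q_{1,k}/(im),0,0)$ on $\Gamma$. It equals $-\eta'(0,0,u_k,0)$ off $\Gamma$, where $u_k=q_{1,k}/(i\tau_k)$ unless $k=0$. Hence
$$\mathcal ET=(\eta+\eta'H)\mathcal E$$
for a matrix multiplier with $|H_k(r)|\le C/\langle k\rangle$. For $g$ bounded in $L^2$ it follows that
$$\|\eta'Hwg\|+\|\eta'H^*wg\|\le o(1)\|\eta wg\|+C\Lambda^{-2s}. \tag{5.2}$$

Put $V=TwU-\tilde U$. Its first component $V_1$ vanishes at $r=0$. Let $E=\|\eta we\|$ and $E_0=\|\mathcal E\tilde U\|+\Lambda^{-1.4s}$. By (5.1), (5.2) and the smallness of $w$ at low frequencies,
$$\|\mathcal EV-\eta we\|+\|V_1\|_{-1}\le o(1)E+CE_0,$$
$$\|(\eta+\eta'H^*)wF-G\mathcal EV\|\le(C_N\delta+o(1))E+CE_0 .$$
Integration by parts and Lemma 6(a), whose proof does not use the splitting of $h$, give
$$\langle(\eta+\eta'H^*)wF,\mathcal EV\rangle=\langle F,\mathcal E\,wTV\rangle=-\langle w\varrho,TV\rangle=O(\mu\Lambda^{-3s})=O(E_0^2).$$
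Applying (2.5) to $V$, we obtain
$$N^{-1}\|\mathcal EV\|^2\le\big((C_N\delta+o(1))E+CE_0\big)\|\mathcal EV\|+o(1)E^2+CE_0^2 .$$
For $\delta$ small in terms of $N$, this gives $E\le CE_0$. ∎

The next lemma says that $X$ is almost as regular as the wall in the angular variables, even when $R$ is much larger than $K$.

**Lemma 8.** *$X$ has order $0.9R$ on some collar.*

*Proof.* Suppose $X$ has order $s\in[100,R-3]$ on $[0,r_1]$. Let $r_2=r_1/2$ and $s_1=\min(1.4s,R-3)$. We show that $X$ has order $0.96s_1$ on $[0,r_2]$. Finitely many repetitions then prove the lemma.

Use Lemma 6 with $h^\circ=S_\Lambda h$, so that $\|h^\sharp\|_{C^3}=O(\Lambda^{3-R})$. The weight $w(k)=\exp(-(\mu-|k|)_+/\Lambda')$ is admissible. By Lemma 6(c), $\|wu(0,\cdot)\|_{H^1}=O(\Lambda^{-s_1})$.

Apply Lemma 7 with $\tilde v=0$ and with $\tilde u$ equal to $wu(0,\cdot)$ times a fixed cutoff in $r$. Writing $P_\mu$ for the projection onto $|k|\ge\mu$, we get $\|P_\mu e\|=O(\Lambda^{-s_1})$ on $[0,r_2]$. Interpolation with the $H^{K-2}$ bound gives $\|P_\mu e\|_{H^1}=O(\Lambda^{-0.99s_1})$.

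We now recover $\xi$. The identities $\partial_\theta v=-q_3-\partial_ru$ and $Dv=q_2+u$ control $P_\mu v$. Since $P_{2\mu}F=P_{2\mu}(G^\circ P_\mu e)$, Lemma 6(b) controls $P_{2\mu}(\xi\cdot B)$. Thus
$$\|P_{2\mu}(u,v,\xi\cdot B)\|=O(\Lambda^{-0.99s_1}).$$
Because $B\cdot DX\neq0$, $\xi$ is a matrix of coefficients times $(u,v,\xi\cdot B)$. By (4.1), truncating that matrix at frequency $\Lambda'$ causes an error $O(\Lambda^{-2s})$. Hence
$$\|(1-S_{6\mu})X\|\le C\|P_{3\mu}\xi\|=O(\Lambda^{-0.99s_1}).$$
Interpolate with the $H^K$ bound and use $H^{n+6}\subset C^{n+4}$. This gives
$$\|(1-S_{6\mu})X\|_{C^{n+4}}=O(\Lambda^{-0.98s_1})=O(\mu^{-0.96s_1}).\qquad∎$$

## 6. A mode that resonates next to the wall

Put $\sigma_j=A\cdot(\varphi_{\lambda_j}*\nu_j)\circ\Theta$, and write $\sigma_j=\sum_k\hat\sigma_j(k)e^{ik\cdot y}$. The wall was chosen before $\iota_0$, $A$ and $\Theta$ were known. It nevertheless contains an almost isolated resonant mode.

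**Lemma 9.** *Let $0<t<1$. There are arbitrarily large $j$, and frequencies $k_*=(m_*,m_*')$ with $m_*>0$ and $\lambda_j^{0.99}\le|k_*|\le\lambda_j$, such that*
$$\sum_l\langle l\rangle^{-4}\,|\hat\sigma_j(k_*+l)-\mathbf 1_{l=0}|^2<t. \tag{6.1}$$
*Moreover $\tau^0_{k_*}\in(-2t,-t)$ if $\iota_0$ is irrational, and $\tau^0_{k_*}=0$ if $\iota_0$ is rational.*

*Proof.* Infinitely many frequencies satisfy the condition on $\tau^0$. Choose one, $l_0$, with $\langle2l_0\rangle^{-4}<t$.

For $\nu=\sum_ic_i\delta_{\Theta(y_i)}$, put
$$\gamma(k)=\sum_i\frac{c_iA(y_i)}{4\pi^2|\det\partial\Theta(y_i)|}\,e^{-ik\cdot y_i}.$$
A change of variables shows that, when $\nu_j=\nu$,
$$|\hat\sigma_j(k)|\le C_\nu,\qquad|\hat\sigma_j(k)-\gamma(k)|\le C_\nu\langle k\rangle/\lambda_j. \tag{6.2}$$
Riemann sums approximate the measure $2\cos(l_0\cdot y)\,dy/4\pi^2$ in $H^{-2}(\mathbb T^2)$. The map $y\mapsto\delta_y$ is continuous into $H^{-2}$, and $A\neq0$. So we can fix $\nu$ in our list with
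$$\sum_l\langle l\rangle^{-4}|\gamma(l_0+l)-\mathbf 1_{l=0}|^2<t. \tag{6.3}$$

Let $\kappa>0$. For $m=0,M_j,\dots,PM_j$, where $M_j=\lceil\lambda_j^{0.995}\rceil$, consider $k=(m,-\lfloor\iota_0m\rfloor)$. The points $(\tau_k^0,(e^{ik\cdot y_i})_i)$ lie in a fixed compact set. If $P=P(\kappa,\nu)$ is large, two of them are $\kappa$-close. The difference $k'$ of the two frequencies has first component in $[M_j,PM_j]$, and
$$|\tau^0_{k'}|<\kappa,\qquad|e^{ik'\cdot y_i}-1|<\kappa\quad\text{for all }i .$$
If $\iota_0$ is rational and $\kappa$ is small, then $\tau^0_{k'}=0$.

Put $k_*=k'+l_0$. Then $|\gamma(k_*+l)-\gamma(l_0+l)|\le C_\nu\kappa$ for all $l$. Fix $\kappa$ small, and let $j\to\infty$ through indices with $\nu_j=\nu$. The claim follows from (6.2), (6.3) and dominated convergence. ∎

Now let $t\to0$ along a sequence. For each $t$, choose $j$ and $k_*$ as in Lemma 9 with $|k_*|\ge1/t$. Set
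$$\mu=|k_*|,\qquad\Lambda=\mu^{1/1.02},\qquad\varepsilon=\lambda_j^{-R-3},\qquad s=0.9R .$$
We work on the collar $[0,r_1]$ given by Lemma 8, and put $r_2=r_1/2$. All constants below are independent of $t$. Since $\lambda_j^{0.97}\le\Lambda\le\lambda_j$,
$$\Lambda^{-1.4s}\le\lambda_j^{-1.22R}=o(\varepsilon/\mu). \tag{6.4}$$

By (3.1), Lemma 6 applies with $h^\circ=\sum_{i<j}h_i$, and $h^\sharp=h_j+O(\Lambda^{-\infty})$ in $C^3$. Hence
$$u(0,\cdot)-\varepsilon\sigma_j\approx0\ \text{ in }C^1,\qquad\text{and so}\qquad u_{k_*}(0)/\varepsilon\to1. \tag{6.5}$$

For a large fixed $L=L(\delta)$, the weight
$$w(k)=(1+|k-k_*|/L)^{-3}\,e^{-|k-k_*|/\Lambda'}$$
is admissible. Indeed, $w(k+l)/w(k)$ and its reciprocal are at most $(1+|l|/L)^3e^{|l|/\Lambda'}$.

Let $\Delta=\{k:|k-k_*|\le m_*/2\}$. Since $\tau^0_{k_*}\to0$, we have $m_*\asymp\mu$. So $m\asymp\mu$ on $\Delta$, and $w=O(\Lambda^{-\infty})$ off $\Delta$.

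**Lemma 10.** $\|we\|^2_{L^2([0,r_2]\times\mathbb T^2)}\le C\varepsilon^2t/\mu$.

*Proof.* Let $\chi_0\in C_c^\infty([0,1))$ with $\chi_0(0)=1$. Put $g_k=w(k)u_k(0)$. Put $\ell_{k_*}=t/\mu$, and $\ell_k=1/\mu$ for $k\neq k_*$. Define
$$\tilde u_k=g_k\,\chi_0(r/\ell_k),\qquad\tilde v_k=-\frac{\partial_r\tilde u_k}{im}\ \ (k\in\Delta),\qquad\tilde v_k=0\ \ (k\notin\Delta).$$
Since $t\ge1/\mu$, we have $\|\tilde U\|=O(\mu\Lambda^{-s})$. The modes off $\Delta$ contribute $O(\Lambda^{-\infty})$ to $\|\mathcal E\tilde U\|$. On $\Delta$,
$$(\mathcal E\tilde U)_k=\big(i\tau_k\tilde u_k,\ -\partial_r(\tau_k\tilde u_k)/m,\ 0,\ \tilde u_k\big).$$
On the support of $\tilde u_k$ we have $|\tau_k|\le C\langle k-k_*\rangle$, and $|\tau_k|\le Ct$ if $k=k_*$. Therefore
$$\|\mathcal E\tilde U\|^2\le\frac C\mu\Big(t|g_{k_*}|^2+\sum_{k\in\Delta\setminus\{k_*\}}\langle k-k_*\rangle^2|g_k|^2\Big)+O(\Lambda^{-\infty}).$$
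By (6.1), (6.4) and (6.5), this is at most $C\varepsilon^2t/\mu$. Apply Lemma 7 and (6.4). ∎

## 7. Smoothness across the resonance is impossible

For $k\in\Delta$ write $\tau_k(r)=m(r-r_k)$. Define a length $\ell$ and a function $\chi$ on $[0,2]$ as follows.

- If $\iota_0$ is irrational, let $\ell=r_{k_*}\asymp t/\mu$ and $\chi(x)=x(2-x)$.
- If $\iota_0$ is rational, let $\ell=1/\mu$ and $\chi(x)=2-x$.

Put $x=r/\ell$ and $x_k=r_k/\ell$. From now on we divide $e$, $F$ and $\varrho$ by $\varepsilon$, keep their names, and integrate with respect to $dx$. Lemma 10 and (6.5) become
$$\|we\|^2_{L^2((0,r_2/\ell)\times\mathbb T^2)}\le\frac{Ct}{\mu\ell},\qquad u_{k_*}(0)\to1. \tag{7.1}$$

For each $k\in\Delta$, omitting the index $k$ on the unknowns, we have
$$\partial_xq_1=-i\ell(mq_2+\tau_kq_3),\qquad\partial_xF_3=\ell(i\tau_kF_1+F_2-F_4-\varrho_1), \tag{7.2}$$
$$\begin{aligned}(x-x_k)(\partial_xu+\ell q_3)&=-q_2-u,\\(x-x_k)(\partial_xF_2-im\ell F_1)&=-F_4-\varrho_1+\frac{\partial_r\varrho_2}{im}.\end{aligned} \tag{7.3}$$
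Equations (7.2) restate (2.3) and the first formula in (2.4). To obtain (7.3), substitute into them $q_1=i\tau_ku$ and $F_3=(r-r_k)F_2-\varrho_2/(im)$.

By Lemma 6(a) and (6.4), the terms containing $\varrho$ are negligible. More precisely, after multiplication by $w$, they and their first $n$ derivatives in $x$ are $o(1)$ in $L^2_y$, uniformly in $x$.

### Division by $x-x_k$

**Lemma 11.** *Let $g\in C^n[0,2]$ and $\tilde g=(x-x_*)g$, with $x_*\in\mathbb R$. If $\chi(0)=0$ or $x_*\ge0$, then in $L^2(0,2)$*
$$\|\chi^ng^{(n-1)}\|\le\frac2n\|\chi^n\tilde g^{(n)}\|+C\sum_{i<n}\|\chi^i\tilde g^{(i)}\|,$$
*with $C$ independent of $x_*$. The same holds for $x_*\le-c<0$, with $C$ depending on $c$.*

*Proof.* The last case is Leibniz's rule. In the other cases, for $1\le i\le n$, multiply
$$\tilde g^{(i)}=(x-x_*)g^{(i)}+i\,g^{(i-1)}$$
by $\chi^{2i}\overline{g^{(i-1)}}$, take real parts and integrate by parts. The boundary term $\frac12x_*\chi(0)^{2i}|g^{(i-1)}(0)|^2$ is nonnegative. Since $|\chi'|\le2$,
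$$(i-\tfrac12)\|\chi^ig^{(i-1)}\|\le\|\chi^i\tilde g^{(i)}\|+2i\,\|\chi^{i-1}(x-x_*)g^{(i-1)}\|.$$
Now use $(x-x_*)g^{(i-1)}=\tilde g^{(i-1)}-(i-1)g^{(i-2)}$ and induct on $i$. ∎

The factor $2/n$ turns the qualitative smoothness of the chart into a uniform estimate. Put
$$J_i=\|\chi^i\,w\,\partial_x^ie\|_{L^2((0,2)\times\mathbb T^2)}.$$

**Lemma 12.** *If $n$ is large enough in terms of $N$ alone, then $\sum_{i\le n}J_i\le CJ_0+o(1)$.*

*Proof.* Let $\mathcal R$ denote any quantity bounded by $C\sum_{i<n}J_i+o(1)$. By (5.1) and Leibniz's rule,
$$\|\chi^iw\,\partial_x^iF\|\le C_NJ_i+C\sum_{i'<i}J_{i'}\qquad(i\le n). \tag{7.4}$$
Since $G_0\ge C_N^{-1}$, the linear map
$$e\mapsto\big(e_1,(Ge)_2,(Ge)_3,e_4\big) \tag{7.5}$$
has an inverse of norm at most $C_N$. With $\delta(N)$ small, (5.1) therefore gives
$$J_n\le C_N\|\chi^nw\,\partial_x^n(q_1,F_2,F_3,u)\|+\mathcal R .$$

The modes off $\Delta$ contribute $o(1)$. On $\Delta$, the factors $m\ell$ and $\ell\tau_k$ are bounded together with their $x$-derivatives. Differentiating (7.2) $n-1$ times shows that $q_1$ and $F_3$ contribute $\mathcal R$.

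For $u$ and $F_2$, apply Lemma 11 to (7.3), mode by mode. Its hypotheses hold. In the irrational case $\chi(0)=0$. In the rational case the numbers $\tau^0_k$ lie in a discrete subgroup of $\mathbb R$, so $x_k=0$ or $|x_k|\ge c$. Summing with the weight $w$ and using (7.4), we get
$$J_n\le\frac{C_N}nJ_n+\mathcal R .$$
For $n\ge2C_N$ this gives $J_n\le\mathcal R$.

Finally, $\sum_{i<n}J_i\le\kappa J_n+C_\kappa J_0$ for every $\kappa>0$. To see this, partition $(0,2)$ into intervals on which $\chi$ is comparable to their length, apply the usual interpolation inequality on each, and sum. Taking $\kappa$ small proves the lemma. ∎

### Conclusion when $\iota_0$ is rational

Here $\mu\ell=1$, so (7.1) gives $J_0\to0$. By Lemma 12, $J_1\to0$. Since $w(k_*)=1$ and $\chi\ge1$ on $(0,1)$, it follows that $u_{k_*}\to0$ in $H^1(0,1)$. This contradicts $u_{k_*}(0)\to1$.

### Conclusion when $\iota_0$ is irrational

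Here $x_{k_*}=1$ and $\mu\ell\asymp t\to0$, and the norm in (7.1) is bounded. Extend $e$ by zero beyond $r_2/\ell$. Along a subsequence, $e_{k_*+l}$ converges weakly in $L^2(0,\infty)$ for every $l\in\mathbb Z^2$. Since $w(k_*+l)\to(1+|l|/L)^{-3}$, the limits are the Fourier coefficients of some
$$e^\infty\in L^2\big((0,\infty);H^{-3}(\mathbb T^2)\big).$$

On bounded intervals, $F_{k_*+l}$ converges weakly to the $l$-th coefficient of $F^\infty=G(0,\cdot)e^\infty$. Indeed, for fixed $l$ the convolution $\sum_{|l'|\le\Lambda'}G^\circ_{l'}e_{k_*+l-l'}$ has uniformly small tails, because $|G^\circ_{l'}|\le C\langle l'\rangle^{-6}$ and $\|e_{k_*+l-l'}\|\le C_l\langle l'\rangle^3$.

We pass to the limit in the equations. Since $\mu\ell\to0$, (7.2) shows that $q_1^\infty$ and $F_3^\infty$ do not depend on $x$. They are square integrable on $(0,\infty)$, so they vanish.

For $l\ne0$ we have $\tau_l^0\neq0$, and hence $|x_{k_*+l}|\to\infty$. Dividing (7.3) by $x-x_{k_*+l}$ shows that $u_l^\infty$ and $F_{2,l}^\infty$ are constant, and therefore zero.

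Thus $Z=(u^\infty,F_2^\infty)$ depends only on $x$. Inverting (7.5) at $r=0$ expresses $e^\infty$ and $F^\infty$ as $Z(x)$ times matrices that depend only on $y$ and are bounded by $C_N$. The limit of (7.3) for $k=k_*$ is therefore
$$(x-1)Z'=\mathsf MZ,\qquad Z\in L^2(0,\infty),$$
where $\mathsf M$ is a constant $2\times2$ matrix with $|\mathsf M|\le C_N$. We fix $n=n(N)$ so large that Lemma 12 holds and $n-1$ exceeds this $C_N$.

Three facts now conflict.

1. **$Z(0)\ne0$.** By (7.3), $u_{k_*}$ is bounded in $H^1(0,\frac12)$. So (7.1) gives $u^\infty(0)=1$.

2. **$Z=0$ on $(1,\infty)$.** The function $W(\omega)=\exp(\omega/2)\,Z(1+\exp\omega)$ lies in $L^2(\mathbb R)$ and solves $W'=(\mathsf M+\frac12)W$. Its Fourier transform vanishes outside a finite set, so $W=0$.

3. **$Z\in H^n(\frac12,\frac32)$.** This follows from Lemma 12 and (7.4).

By facts 2 and 3, $|Z(x)|=O((1-x)^{n-1})$ as $x\uparrow1$. On the other hand, Gronwall's inequality gives
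$$|Z(x)|\ge|Z(0)|\,(1-x)^{|\mathsf M|}\qquad(0<x<1).$$
Since $n-1>|\mathsf M|$, this contradicts fact 1. Proposition 5 follows, and with it Theorem 1 and Corollary 2. ∎
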